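# Subfactors of the free group factor with finite nonzero entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $c\in(0,\infty)$ we construct a group factor that embeds in $L\mathbb F_2$ and has 1-bounded entropy exactly $c$. These are the first von Neumann algebras shown to have finite nonzero 1-bounded entropy. They give continuum many pairwise non-isomorphic nonamenable subfactors of $L\mathbb F_2$, none of which is a free group factor, and they answer a question of Peterson negatively. We also construct a group $\Gamma$ with $\beta_1^{(2)}(\Gamma)=0$ and $L\Gamma\cong L\mathbb F_\infty$. Thus vanishing of the first $\ell^2$-Betti number is not an invariant of the group factor.

## 1. Introduction

Voiculescu's free entropy [V2] measures the volume of the set of matrix tuples that approximate a given tuple of operators. Szarek and Voiculescu [SV] studied these volumes through restricted Minkowski sums. A central hope for the theory was that such volumes would give a numerical invariant of II$_1$ factors, as entropy does for dynamical systems.

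### What was known

The first candidate was free entropy dimension $\delta_0$. It is not an invariant: OpenAI [O] recently showed that all interpolated free group factors are isomorphic (see also [S2]).

The quantity that is an invariant is the *1-bounded entropy* $h(M)$ of Jung [J] and Hayes [H1]. For Connes-embeddable algebras it lies in $[0,\infty]$, but every value computed so far has been $0$ or $\infty$. It is finite for property (T) factors [HJK1] and for finitely presented sofic groups with $\beta_1^{(2)}=0$ [S1]. Whether any algebra satisfies $0<h(M)<\infty$ was open [HJK1, §1.1].

A second well-known problem asks whether every nonamenable subfactor of a free group factor is an interpolated free group factor. This would be the analogue of the Nielsen–Schreier theorem. Such subfactors are strongly solid [OP]. They also have $h>0$, by the solution of the Peterson–Thom conjecture [H2, BeC, BoC, HJK2]. Peterson asked whether every finitely generated nonamenable subalgebra has at least a generating tuple with $\delta_0>1$ [H1, Question 1.11].

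Finally, [O] shows that $L\Gamma$ does not determine the value of $\beta_1^{(2)}(\Gamma)$. Whether it determines if this number vanishes remained open [S2, §1].

### Results

**Theorem A.** For every $c\in(0,\infty)$ there is a countable, nonamenable, ICC, locally virtually free group $\Gamma_c$ such that
$$h(L\Gamma_c)=c\qquad\text{and}\qquad L\Gamma_c\hookrightarrow L\mathbb F_2 .$$
The factor $L\Gamma_c$ is finitely generated.

**Corollary B.**

1. The invariant $h$ takes every value in $[0,\infty]$ on subfactors of $L\mathbb F_2$.
2. The subfactors $L\Gamma_c$ are pairwise non-isomorphic and have trivial fundamental group. None is an interpolated free group factor.
3. Peterson's question has a negative answer.

*Proof.* The hyperfinite factor has $h=0$, and interpolated free group factors have $h=\infty$. Amplifications satisfy $h(M^t)=t^{-2}h(M)$ [HJK1, Proposition 1.3]. If $h(M)<\infty$, every finite self-adjoint generating tuple has $\delta_0\le1$ [J, H1]. ∎

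**Theorem C.** There is a countable, ICC, locally virtually free group $\Gamma_\infty$ of fixed price one, and hence with $\beta_1^{(2)}(\Gamma_\infty)=0$, such that $L\Gamma_\infty\cong L\mathbb F_\infty$.

By [O] it follows that $L\Gamma_\infty\cong L\mathbb F_2$ as well. Our proofs do not use the isomorphism theorem of [O].

### Method and credits

We use groups generated by a fixed locally finite group and by "letters" of fractional weight. If the total weight is $\eta$, words of length $L$ carry entropy at most about $\frac12\eta\log L$. Conversely, a subalgebra containing the letters up to an error $L^{-1/2}$ has at least about this much entropy.

The main step, Proposition 4.1, removes just under half of the weight. It causes an error $\varepsilon$ in the von Neumann algebra and multiplies word lengths by about $\varepsilon^{-2}$. With $\varepsilon\approx L^{-1/2}$, it halves $\eta$ and squares $L$, so $\eta\log L$ hardly changes. Under iteration the errors are summable, and the two entropy bounds have the same limit.

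The flow in Section 3 is that of [O], adapted to amalgamation over a finite group. Exponentiating trace-preserving derivations goes back to [V3]. The idea of moving a long word by a small cocycle is also from [O]. Groups realizing fractional free rank appear in [PS], and limiting generation arguments like that of Section 7 appear in [S3, O]. The new ingredients are the elimination of letters with sharp exponents and the matching entropy estimates.

Throughout, embeddings and automorphisms of von Neumann algebras are unital, normal and trace preserving. We regard a group $G$ as a subset of $LG$.

## 2. The groups

Let $A=\bigoplus_{i\ge1}\mathrm{Sym}(3)$. For $k\ge0$, let $A_k$ be generated by the transpositions $(12)$ in the first $2k$ coordinates. It is abelian of order $4^k$.

An *alphabet* is a countable set $X$ whose elements, called *letters*, have *levels* $l(x)\in\{0,1,2,\dots\}$. Put $A_x=A_{l(x)}$ and
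$$\eta(X)=\sum_{x\in X}4^{-l(x)},\qquad G(X)=\langle A,X\mid [x,A_x]=1\ \ (x\in X)\rangle .$$
We call $\eta(X)$ the *weight* of $X$. From the presentation,
$$G(X\sqcup Z)=G(X)*_AG(Z)=\mathbb F\Big(\bigsqcup_{z\in Z}G(X)/A_z\Big)\rtimes G(X), \tag{2.1}$$
where the free generators are the conjugates $gzg^{-1}$.

A word $a_0x_1^{\pm1}a_1\cdots x_n^{\pm1}a_n$ is *reduced* if it has no subword $x^{\pm1}ax^{\mp1}$ with $a\in A_x$. By Britton's lemma, a reduced word with $n\ge1$ does not represent an element of $A$. The *length* $|g|$ is the number $n$ of letters in a reduced word for $g$.

The edge set of the Bass–Serre tree is $E=\bigsqcup_xG(X)/A_x$. Write $ge_x$ both for an edge and for the corresponding basis vector of $\ell^2E$. Define a cocycle by
$$b(gg')=b(g)+gb(g'),\qquad b|_A=0,\qquad b(x)=e_x .$$
Then $b(g)$ is the signed sum of the $|g|$ distinct edges of a geodesic. Hence
$$\|b(g)\|^2=|g|. \tag{2.2}$$

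A *basis* of $G(X)$ is the image of $X$ under an automorphism that fixes $A$ pointwise. Multiplying a basis element of level $j$, on either side, by a word in the other basis elements of level at least $j$ gives another basis.

**Lemma 2.1.** Let $S$ consist of $N$ letters of level $j$, and let $Y$ consist of three letters of level $k>j$. There is an injective homomorphism $G(S)\to G(Y)$ that fixes $A$ and sends each letter to an element of length at most $6\lceil\log_2N\rceil+3$.

*Proof.* Let $a\in A$ equal $(13)$ in coordinates $2j+1,\dots,2k$ and the identity elsewhere. Then $a^2=1$, $a$ commutes with $A_j$, and $ada\notin A_k$ for every $d\in A_k\setminus A_j$.

Write $Y=\{y_1,y_2,y_3\}$ and put $t_i=y_iay_iay_i$. These elements commute with $A_j$. Take a reduced word in three letters of level $j$ and substitute the $t_i$. Cancellation occurs only at subwords $t_i^{\pm1}dt_i^{\mp1}$ with $d\in A_k\setminus A_j$. There $ay_i^{\pm1}dy_i^{\mp1}a$ becomes $ada\notin A_k$, and cancellation stops. The middle letter of every $t_i^{\pm1}$ survives. Therefore
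$$\langle A,t_1,t_2,t_3\rangle=A*_{A_j}(A_j\times\mathbb F_3).$$

Send the letters of $S$ to the elements $ut_3u^{-1}$, where $u$ runs through $N$ distinct positive words of length $\lceil\log_2N\rceil$ in $t_1,t_2$. These elements freely generate a subgroup of $\mathbb F_3$, so the map is injective. ∎

**Lemma 2.2.** $LG(X)$ embeds in $L\mathbb F_\infty$. If $X$ has infinitely many letters of level $0$, then $LG(X)\cong L\mathbb F_\infty$.

*Proof.* Let $\Phi$ be the free Gaussian functor [VDN]. Fix an isomorphism between the algebra of a Haar unitary and that of a semicircular element. Then (2.1) gives
$$LG(X)\cong\Phi(\mathcal H_X)\rtimes A,\qquad \mathcal H_X=\bigoplus_x\ell^2_{\mathbb R}(A/A_x).$$
Each $A_x$ is finite, so $\mathcal H_X$ is a subrepresentation of $\mathcal H=\ell^2_{\mathbb R}(A)^{\oplus\infty}$. Under the extra hypothesis it also contains $\mathcal H$, and so is isomorphic to $\mathcal H$.

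Finally, $\Phi(\mathcal H)\rtimes A\cong LA*L\mathbb F_\infty\cong L\mathbb F_\infty$, because a free product of two diffuse hyperfinite algebras is $L\mathbb F_2$ [D]. ∎

**Lemma 2.3.** Let $\Gamma$ be a direct limit of groups $G(W_j)$, with $W_j\neq\emptyset$, along injective homomorphisms fixing $A$. Then $\Gamma$ is nonamenable, ICC and locally virtually free. If $\eta(W_j)\to0$, then $\Gamma$ has fixed price one and $\beta_1^{(2)}(\Gamma)=0$.

*Proof.* By (2.1), $G(W_j)=\mathbb F\rtimes A$ with $\mathbb F$ free of infinite rank. This group is nonamenable and locally virtually free.

An element with finite conjugacy class centralizes a finite-index subgroup of $\mathbb F$. By uniqueness of roots it centralizes $\mathbb F$. No $A_x$ contains a nontrivial normal subgroup of $A$, so $A$ acts faithfully on the abelianization of $\mathbb F$. The element therefore lies in $\mathbb F$, and so is trivial. All three properties pass to increasing unions.

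Now consider a free probability measure preserving action of $\Gamma$. The orbit relation of $A$ has cost $1$. To generate the action of a letter $x$, it suffices to add its restriction to a fundamental domain for $A_x$. This costs $4^{-l(x)}$. Since $A$ and any infinite subsequence of the $W_j$ generate $\Gamma$, the cost is $1$. Finally, $\beta_1^{(2)}\le\mathrm{cost}-1$ by [G]. ∎

## 3. Trace-preserving flows

Let $\Lambda=G(X)$, and let $Z$ be a finite set of new letters of level $j$. Put $\Omega=\bigsqcup_{z\in Z}\Lambda/A_j$, with base points $\omega_z$. Write $\mathbb R\Omega\subset\ell^2\Omega$ for the finitely supported real vectors.

**Lemma 3.1** (after [O, Proposition 3.1]). Let $q:\Lambda\to\mathbb R\Omega$ be a cocycle that vanishes on $A$ and on all but finitely many letters. There is an automorphism $\alpha$ of $M=LG(X\sqcup Z)$ such that, for $g\in\Lambda$,
$$\|\alpha(g)-g\|_2\le2\|q(g)\|,\qquad\text{and}\qquad \alpha(g)=zg\ \text{ whenever }q(g)=\omega_z .$$

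*Proof.* For $\omega=g\omega_z$, put $s_\omega=g(\arg z)g^{-1}$, with $\arg$ valued in $(-\pi,\pi]$. By (2.1), the $s_\omega$ are free and uniformly distributed on $[-\pi,\pi]$. Thus $s(f)=\sum_\omega f(\omega)s_\omega$ satisfies $\|s(f)\|_2=\frac{\pi}{\sqrt3}\|f\|$.

The weakly dense $*$-algebra $\mathcal A$ generated by $\Lambda$ and the $s_\omega$ is the algebraic crossed product $\mathbb C\langle s_\omega\rangle\rtimes\Lambda$. Equivalently, it is generated by $\mathbb C\Lambda$ and the $s_{\omega_z}$, subject only to the requirement that the $s_{\omega_z}$ commute with $A_j$. Hence
$$\delta(g)=i\,s(q(g))\,g,\qquad \delta(s_{\omega_z})=0$$
defines a $*$-derivation of $\mathcal A$.

*We claim that $\tau\circ\delta=0$.* The derivation preserves each space $\mathbb C\langle s_\omega\rangle g$, so only $g=1$ matters. For $\omega=g\omega_z$ we have
$$\delta(s_\omega)=i[y_\omega,s_\omega],\qquad y_\omega=\sum_{\omega'\ne\omega}q(g)(\omega')\,s_{\omega'} .$$
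The element $y_\omega$ lies in the algebra generated by the other variables, which is free from $s_\omega$. So replacing $s_\omega$ alone by $e^{ity_\omega}s_\omega e^{-ity_\omega}$ preserves the joint distribution. Differentiate at $t=0$ and sum over the variables occurring in a given polynomial. This proves the claim.

The contractions in $A\cup X^{\pm1}\cup\{s_{\omega_z}/\pi\}$ generate $\mathcal A$, and $\delta$ kills all but finitely many of them. So there are $K,d\ge1$ such that the derivative of each generator is a combination of products of at most $d+1$ generators, with coefficients of total modulus at most $K$. For a product $y$ of $n$ generators,
$$\|\delta^ky\|\le K^k\,n(n+d)\cdots(n+(k-1)d).$$
Therefore the series $e^{t\delta}y$ converges absolutely in norm for all $y\in\mathcal A$ and $|t|<1/(Kd)$. By the Leibniz rule, $e^{t\delta}$ is multiplicative.

On $L^2M$, the operator $\delta$ is skew-symmetric and its domain consists of analytic vectors. By Nelson's theorem its closure generates a unitary group $V_t$. We have $V_t1=1$, and $V_tyV_t^*=e^{t\delta}y$ for $y\in\mathcal A$ and small $|t|$. Hence $\alpha_t=\operatorname{Ad}V_t$ is a one-parameter group of automorphisms of $M$, and
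$$\|\alpha_1(g)-g\|_2\le\|\delta g\|_2\le2\|q(g)\| .$$

If $q(g)=\omega_z$, the series gives $\alpha_t(g)=e^{its_{\omega_z}}g$ for small $|t|$. Since $\alpha_t$ fixes $s_{\omega_z}$, this holds for all $t$. Take $\alpha=\alpha_1$. ∎

## 4. Eliminating letters

**Proposition 4.1.** Suppose we are given:

- an alphabet $W=C\sqcup W'$, where $C$ consists of $m\ge1$ letters of level $j$;
- a finite set $U\subset W'$ of letters of level at least $j$, with $\mu:=4^j\eta(U)>m$;
- a set $Y$ of three new letters of a common level greater than $j$;
- an integer $r\ge2/(\mu-m)$ divisible by $4^{l(u)-j}$ for every $u\in U$.

Put $n=\mu r$ and
$$\varepsilon=\frac{10\sqrt\mu}{(\mu-m)\sqrt r},\qquad \ell=(n+1)\big(6\lceil\log_2(m(n+1))\rceil+4\big).$$
Then there are an injective homomorphism $\iota:G(W)\to G(W'\sqcup Y)$ fixing $G(W')$, and an automorphism $\theta$ of $LG(W\sqcup Y)$ fixing $G(Y)$, such that for all $g\in G(W)$,
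$$\|\theta(\iota(g))-g\|_2\le\varepsilon\,|g|^{1/2},\qquad |\iota(g)|\le\ell\,|g| .$$

*Proof.* Write $D=A_j$.

**Step 1: long words.** Choose a list $u_1,\dots,u_n$ in which each $u\in U$ occurs $r/[A_u:D]$ times. Introduce new letters of level $j$,
$$S=\{t_{x,k}:x\in C,\ 1\le k\le n\}.$$
In $\Lambda=G(W\sqcup S)$, define
$$p_{x,k}=t_{x,1}u_1t_{x,2}\cdots u_{k-1}t_{x,k},\qquad w_x=p_{x,n}u_n,\qquad v_x=w_xx .$$
All these elements commute with $D$. Put $V=\{v_x\}$. Both $W\sqcup\{p_{x,k}\}$ and $W'\sqcup S\sqcup V$ are bases of $\Lambda$.

**Step 2: a spectral bound.** Let $\Omega=\bigsqcup_{x\in C}\Lambda/D$, with base points $\omega_x$. Let $E_U$ and $E_C$ be the sets of edges of the tree of $\Lambda$ labelled by $U$ and by $C$. Let $b_U$ and $b_C$ be the corresponding components of $b$. Define an equivariant operator
$$T:\ell^2\Omega\to\ell^2E_U,\qquad T(g\omega_x)=g\,b_U(v_x)=\sum_{k=1}^n gp_{x,k}e_{u_k}.$$

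This is the adjacency operator of a bipartite graph on $\Omega\sqcup E_U$. In that graph an edge labelled $p_{x,k}$ joins $g\omega_x$ to $gp_{x,k}e_{u_k}$. Vertices in $\Omega$ have degree $n$. A vertex $ge_u$ meets $[A_u:D]$ edges for each pair $(x,k)$ with $u_k=u$, so it has degree $mr$. In particular $T$ is bounded, and both $T$ and $T^*$ preserve finite support.

The graph is a forest. To see this, consider a path of two edges with labels $p,p'$ from $g\omega_x$ to $g'\omega_{x'}$. Then $g'=gpa(p')^{-1}$ for some $a\in A$. If the path does not backtrack, then $p\ne p'$ or $a\notin D$. The next edge of a nonbacktracking path has a label different from $p'$. A cycle would therefore give
$$p_1a_1(p_1')^{-1}\,p_2a_2(p_2')^{-1}\cdots p_ia_i(p_i')^{-1}\in D,$$
with the left side reduced in the basis $W\sqcup\{p_{x,k}\}$. This contradicts Britton's lemma.

Choose a root in each component. Write $T=T_1+T_2$, where $T_1$ sends a vertex to the sum of its children, and $T_2$ sends it to its parent (or to $0$ for a root). Distinct vertices have disjoint sets of children, so $\|T_1f\|\ge\sqrt{n-1}\,\|f\|$. Also $\|T_2\|\le\sqrt{mr}$. Hence $T$ is bounded below by
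$$\sqrt{n-1}-\sqrt{mr}\ \ge\ \frac{(\mu-m)r-1}{2\sqrt{\mu r}}\ \ge\ \frac{(\mu-m)\sqrt r}{4\sqrt\mu}=\frac5{2\varepsilon}.$$

**Step 3: a small cocycle.** The left inverse $(T^*T)^{-1}T^*$ of $T$ has norm at most $2\varepsilon/5$. By polynomial approximation there is a real polynomial $P$ such that $R=P(T^*T)T^*$ satisfies
$$\|R\|+\|1-RT\|\le\varepsilon/2 .$$
Let $Q:\ell^2E_C\to\ell^2\Omega$ be the equivariant unitary with $Q(gw_xe_x)=g\omega_x$. Put
$$q(g)=R\,b_U(g)+(1-RT)\,Q\,b_C(g).$$
This is a cocycle $\Lambda\to\mathbb R\Omega$. It vanishes on $A$ and on every letter outside $U\cup C$. By (2.2), and because $b_U(v_x)=T\omega_x$ and $b_C(v_x)=w_xe_x$,
$$\|q(g)\|\le\tfrac\varepsilon2|g|^{1/2},\qquad q(v_x)=\omega_x .$$

Apply Lemma 3.1 with new letters $Z=\{z_x:x\in C\}$. We obtain an automorphism $\alpha$ of $LG(W\sqcup S\sqcup Z)$ that fixes $A$ and $S$ and satisfies
$$\alpha(v_x)=v_x':=z_xv_x,\qquad\|\alpha(g)-g\|_2\le\varepsilon|g|^{1/2}\quad(g\in G(W)). \tag{4.1}$$

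**Step 4: change of basis.** Put $V'=\{v'_x\}$. The group $G(W\sqcup S\sqcup Z)$ has the two bases
$$W'\sqcup Z\sqcup S\sqcup V\qquad\text{and}\qquad W\sqcup S\sqcup V'.$$
Use the first in the domain of $\alpha$ and the second in its range. Identify $G(S\sqcup V)$ with $G(S\sqcup V')$ in the obvious way, and call this group $H$. Then $\alpha$ is an isomorphism
$$L\big(G(W'\sqcup Z)*_AH\big)\longrightarrow L\big(G(W)*_AH\big)$$
that is the identity on $LH$.

Embed $H$ in $G(Y)$ by Lemma 2.1, with $N=m(n+1)$. The free product of $\alpha$ with the identity of $LG(Y)$, amalgamated over $LH$, is an isomorphism
$$\theta:LG(W'\sqcup Z\sqcup Y)\longrightarrow LG(W\sqcup Y).$$
Renaming $Z$ as $C$ in the domain makes $\theta$ an automorphism.

Let $\iota$ be the composite inclusion
$$G(W)\subset\Lambda=G(W')*_AH\subset G(W')*_AG(Y).$$
Then $\theta(\iota(g))=\alpha(g)$, so (4.1) gives the first estimate. For the second, note that $x=w_x^{-1}v_x$ is a word with $n$ letters from $U$ and $n+1$ letters from $S\sqcup V$, and apply Lemma 2.1. ∎

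## 5. Entropy estimates

### 5.1. Definition

Let $(M,\tau)$ be a tracial von Neumann algebra, let $I\subset\mathcal U(M)$ be finite, and let $\gamma>0$. An *$(I,\gamma)$-microstate* is a map $\sigma:\mathcal U(M)\to U(n)$ such that
$$|\operatorname{tr}\sigma(u)-\tau(u)|<\gamma,\qquad\|\sigma(uv)-\sigma(u)\sigma(v)\|_2<\gamma\qquad(u,v\in I).$$
The matrix trace and 2-norm are normalized. For finite $F\subset\mathcal U(M)$, put
$$d_F(\sigma,\sigma')=\min_{k\in U(n)}\max_{u\in F}\|k\sigma(u)k^*-\sigma'(u)\|_2 .$$
Let $P_n(F,\varepsilon;I,\gamma)$ be the largest number of $(I,\gamma)$-microstates with pairwise $d_F$-distances greater than $\varepsilon$. Define
$$h_\varepsilon(F:M)=\inf_{I,\gamma}\ \limsup_{n\to\infty}\ n^{-2}\log P_n(F,\varepsilon;I,\gamma).$$

For a diffuse subalgebra $N\subset M$, let $h(N:M)$ be the supremum of $h_\varepsilon(F:M)$ over $\varepsilon>0$ and over the finite subsets $F$ of a set of unitaries generating $N$. The Jung–Hayes theorem says that this does not depend on the generating set [H1, Theorem A.9]. One puts $h(M)=h(M:M)$.

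This is the usual orbital definition [HJK1, §2.2; HJK2, Appendix], applied to real and imaginary parts of unitaries. Indeed, approximately unitary matrices are close to unitary ones, and packing and covering numbers give the same supremum over $\varepsilon$.

We use two elementary facts.

- Enlarging $M$ can only decrease $h_\varepsilon(F:M)$. In particular, $h(N)\ge h(N:M)$.
- If $M=LG$ and $F\subset G$, it suffices to take $I\subset G$. The reason is that a trace-preserving homomorphism from $G$ into a matrix ultraproduct extends to $LG$.

### 5.2. Matrix models

Let $X_1\subset X$ be finite and nonempty. Let $B_1\le A$ be a finite subgroup containing $A_x$ for every $x\in X_1$. Put
$$G_1=\langle B_1,X_1\rangle=\mathbb F\Big(\bigsqcup_{x\in X_1}B_1/A_x\Big)\rtimes B_1 .$$
Let $\rho:B_1\to U(n)$ be the sum of $\lfloor n/|B_1|\rfloor$ regular representations and a trivial representation of the remaining dimension. The homomorphisms $G_1\to U(n)$ extending $\rho$ are parametrized by the compact group
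$$\mathcal K=\prod_{x\in X_1}\mathcal U(\rho(A_x)').$$
Let $\nu$ be its Haar probability measure. The factor indexed by $x$ has dimension $d_x$, where $n^2/|A_x|\le d_x\le n^2/|A_x|+O(n)$. Thus $d=\dim\mathcal K$ satisfies $d/n^2\to\eta(X_1)$.

Take independent GUE matrices $g_x$ with $\mathbb E\operatorname{tr}g_x^2=1$, and put
$$\xi_x=|A_x|^{-1/2}\sum_{a\in A_x}\rho(a)g_x\rho(a)^* .$$
This is an isotropic Gaussian vector in the self-adjoint part of $\rho(A_x)'$. Its variance per coordinate is $|A_x|/n^2\ge1/d_x$. It is a direct sum of GUE blocks, and $\|\xi_x\|\to2$ in probability.

We need the following consequence of Voiculescu's asymptotic freeness theorem [V1].

**(AF)** Let $H$ be $B_1$ or $G_1$. Let $\sigma_n:H\to U(n)$ be deterministic homomorphisms extending $\rho$, with $\operatorname{tr}\sigma_n(g)\to\tau(g)$ for all $g\in H$. Then the matrices $\sigma_n(g)\xi_x\sigma_n(g)^*$, indexed by $\bigsqcup_xH/A_x$, converge in moments, in probability, to a standard free semicircular system. The convergence is joint with $\sigma_n$, and the limit is the crossed product by $H$.

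Indeed, the $g_x$ converge to a free semicircular system $(s_x)$ that is free from $LH$. The conjugates $gs_xg^{-1}$ then form a free semicircular system, and so do their normalized sums over disjoint cosets.

**Lemma 5.1.** Statements (a) and (b) hold for all large $n$.

(a) For every $r>0$, $\ \nu\{k:\max_x\|k_x-1\|_2\le r\}\le(20r)^d$.

(b) If $0<t\le1/3$ and a Borel set $\mathcal E\subset\mathcal K$ contains $(e^{it\xi_x})_x$ with probability at least $3/4$, then $\nu(\mathcal E)\ge(t/13)^d$.

(c) If $\sigma$ has distribution $\nu$, then $\operatorname{tr}\sigma(g)\to\tau(g)$ in probability for every $g\in G_1$.

*Proof.* Let Vol be the Riemannian volume on $\mathcal K$ for the 2-norm. Put $\mathsf v=\prod_x(2\pi e/d_x)^{d_x/2}$. This bounds the volume of the product of the Euclidean unit balls of dimensions $d_x$.

The differential of $y\mapsto e^{iy}$ has singular values $|e^{i\lambda}-e^{i\lambda'}|/|\lambda-\lambda'|$, where $\lambda,\lambda'$ are eigenvalues of $y$. So this map is 1-Lipschitz. On $\{\|y\|\le1\}$ it is injective, with singular values at least $1/2$.

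Every unitary $k$ equals $e^{iy}$ for some $y\in W^*(k)$ with $\|y\|_2\le\frac\pi2\|k-1\|_2$. Hence the set in (a) has volume at most $(\pi r/2)^d\mathsf v$. In particular, $\operatorname{Vol}\mathcal K\le\pi^d\mathsf v$.

In (b), with probability at least $1/2$ we have both $(e^{it\xi_x})_x\in\mathcal E$ and $\max_x\|t\xi_x\|\le1$. The density of $(t\xi_x)_x$ is at most $(\sqrt e/t)^d/\mathsf v$. So for large $n$,
$$\operatorname{Vol}\mathcal E\ge\tfrac12\Big(\frac t{2\sqrt e}\Big)^d\mathsf v\ge(t/4)^d\,\mathsf v .$$
This gives (b). Taking $\mathcal E=\mathcal K$ and $t=1/3$ gives $\operatorname{Vol}\mathcal K\ge12^{-d}\mathsf v$, and (a) follows.

For (c), realize $\sigma(x)$ as the polar part of $\xi_x+i\xi_x'$, where $\xi'$ is an independent copy of $\xi$. By (AF) for $H=B_1$, with the letters doubled, the conjugates of these matrices converge to a free circular system. A circular element has trivial kernel, and its polar part is a Haar unitary [VDN]. So the polar parts converge to free Haar unitaries indexed by $\bigsqcup_xB_1/A_x$, inside the crossed product by $B_1$. This is (c). ∎

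### 5.3. The two bounds

As with the restricted sums of [SV], the upper bound perturbs each microstate only by matrices that are approximately free from it. This is why $\sqrt L$ appears in place of $L$.

**Proposition 5.2.** Let $L\ge1$ and $0<\varepsilon\le1$. If $F\subset G(X)$ is finite and $|g|\le L$ for all $g\in F$, then
$$h_\varepsilon(F:LG(X))\le\eta(X)\log\frac{65\sqrt L}{\varepsilon}.$$

*Proof.* Choose $X_1$ and $B_1$ containing all syllables of reduced words for the elements of $F$. Let $\kappa<h_\varepsilon(F:LG(X))$. A diagonal argument gives, along a subsequence of dimensions $n$, sets $\mathcal S_n$ of at least $e^{\kappa n^2}$ microstates with pairwise distances greater than $\varepsilon$. Their tolerances tend to $0$ and their test sets exhaust $G(X)$.

After conjugation and an $o(1)$ perturbation, each of these microstates restricts to $\rho$ on $B_1$. This is uniqueness of approximate embeddings of the finite-dimensional algebra $\mathbb CB_1$. Each $\sigma(x)$ almost commutes with $\rho(A_x)$. Averaging over $A_x$ and taking a polar part moves it by $o(1)$ into $\mathcal U(\rho(A_x)')$. We may therefore assume that:

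- $\mathcal S_n\subset\mathcal K$, with pairwise $d_F$-distances greater than $\varepsilon/2$;
- for each $g\in G_1$, $\operatorname{tr}\sigma(g)\to\tau(g)$ uniformly over $\sigma\in\mathcal S_n$.

Put $t=\varepsilon/(5\sqrt L)$, and define $\sigma^t\in\mathcal K$ by $\sigma^t(x)=e^{it\xi_x}\sigma(x)$. For $g\in F$, the unitary $\sigma^t(g)\sigma(g)^*$ is a product of $|g|$ unitaries of the form
$$\exp\big(\pm it\,\sigma(g')\xi_x\sigma(g')^*\big),$$
one for each edge $g'e_x$ in $b(g)$. These edges are distinct.

By (AF), along any choice of $\sigma\in\mathcal S_n$, these factors are asymptotically free. Their traces tend to a common real number $\lambda\ge1-t^2/2$. Hence, in probability,
$$\|\sigma^t(g)-\sigma(g)\|_2^2\longrightarrow2-2\lambda^{|g|}\le|g|\,t^2\le(\varepsilon/5)^2 .$$

By Lemma 5.1(b) and invariance of $\nu$, for large $n$ each of the sets
$$\Big\{\sigma'\in\mathcal K:\max_{g\in F}\|\sigma'(g)-\sigma(g)\|_2\le\varepsilon/4\Big\},\qquad\sigma\in\mathcal S_n,$$
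has measure at least $(t/13)^d$. These sets are disjoint. Therefore $\kappa\le\eta(X_1)\log(13/t)$. ∎

**Proposition 5.3.** Let $M=LG(X)$, $X_0\subset X$ and $\varepsilon>0$. Suppose that $LA\subset N\subset M$, and that for each $x\in X_0$ there is a unitary $x'\in N$ with $\|x'-x\|_2\le\varepsilon$. Then
$$h(N:M)\ge\eta(X_0)\log\frac1{1000\,\varepsilon}.$$

*Proof.* We may assume that $X_0$ is finite. Let $B\le A$ be a finite subgroup. Put $F=B\cup X_0$, $F'=B\cup\{x':x\in X_0\}$ and $s=5\varepsilon$.

Sufficiently accurate microstates satisfy $\|\sigma(x)-\sigma(x')\|_2\le2\varepsilon$. On these microstates $d_F\le d_{F'}+4\varepsilon$. Hence
$$h(N:M)\ge h_\varepsilon(F':M)\ge h_s(F:M).$$

Fix a finite $I\subset G(X)$ and $\gamma>0$. Choose $X_1\supset X_0$ and $B_1\supset B$ with $I\subset G_1$. By Lemma 5.1(c), for large $n$ at least half of $\mathcal K$ consists of $(I,\gamma)$-microstates. We bound the measure of a $d_F$-ball of radius $s$.

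Suppose that $k\in U(n)$ witnesses $d_F(\sigma,\sigma')\le s$, where $\sigma,\sigma'\in\mathcal K$. Then $k$ is within $s$ of its average over conjugation by $\rho(B)$. The contractions in $\rho(B)'$ have an $s$-net of cardinality at most
$$J_n=(1+2/s)^{2n^2/|B|+O(n)} .$$
So $k$ is within $2s$ of a contraction $k_0$ in this net, and
$$\|\sigma'(x)-k_0\sigma(x)k_0^*\|_2\le5s\qquad(x\in X_0).$$

For fixed $\sigma$ and $k_0$, this confines $(\sigma'(x))_{x\in X_0}$ to a set of diameter at most $10s$ in each coordinate. By Lemma 5.1(a), applied to $X_0$, the ball has measure at most $J_n(200s)^{d_0}$, where $d_0=\sum_{x\in X_0}d_x$.

The balls around a maximal $s$-separated set of microstates in $\mathcal K$ cover at least half of $\mathcal K$. Therefore
$$h_s(F:M)\ge\eta(X_0)\log\frac1{200s}-\frac2{|B|}\log(1+2/s).$$
Let $|B|\to\infty$. ∎

## 6. Proof of Theorem A

### The group

For $k\ge3$, take disjoint sets $X_k$ of $2^k-6$ letters and $Y_k$ of $3$ letters, all of level $k$. Put
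$$W_j=Y_j\sqcup\bigsqcup_{k\ge j}X_k,\qquad L_j=\exp(c\,2^j-j^2).$$
Then $\eta_j:=\eta(W_j)=2^{1-j}-5\cdot4^{-j}$, so
$$\eta_j\to0,\qquad\tfrac12\,\eta_j\log L_j\to c. \tag{6.1}$$

Apply Proposition 4.1 with $W=W_j$ and
$$C=X_j\sqcup Y_j,\qquad U=X_{j+1}\sqcup\dots\sqcup X_{2j+1},\qquad Y=Y_{j+1},\qquad r=400\cdot8^j\lceil L_j\rceil .$$
Here $W'\sqcup Y=W_{j+1}$, $m=2^j-3$, and $4^{j+1}$ divides $r$. Also
$$\mu=4^j\sum_{k=j+1}^{2j+1}\big(2^{-k}-6\cdot4^{-k}\big)\in\big[2^j-\tfrac52,\ 2^j\big],$$
so $\mu-m\ge1/2$. We obtain maps $\iota_j$ and $\theta_j$ with constants
$$\varepsilon_j\le2^{-j}L_j^{-1/2},\qquad\ell_j=O_c(32^jL_j).$$

Since $L_{j+1}/L_j^2=e^{j^2-2j-1}$, there is $j_0\ge5$ such that $L_j\ge1$ and $\ell_j\le L_{j+1}/L_j$ for all $j\ge j_0$. Define
$$\Gamma_c=\varinjlim_{j\ge j_0}\,\big(G(W_j),\iota_j\big).$$
Lemma 2.3 gives the stated group properties.

For $g\in G(W_i)$ and $j\ge i$, let $g_j$ be its image in $G(W_j)$. Then
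$$|g_j|\le|g|\,L_j/L_i. \tag{6.2}$$

### The upper bound

Let $F\subset\Gamma_c$ be finite and let $0<\varepsilon\le1$. By (6.2) there is $K\ge1$ such that, for all large $j$, the elements of $F$ have length at most $KL_j$ in $G(W_j)$. By Proposition 5.2 and (6.1),
$$h_\varepsilon(F:L\Gamma_c)\le h_\varepsilon(F:LG(W_j))\le\eta_j\log\frac{65\sqrt{KL_j}}\varepsilon\longrightarrow c .$$
Hence $h(L\Gamma_c)\le c$.

### The embedding

Put
$$M_j=LG(W_j\sqcup Y_{j+1}\sqcup Y_{j+2}\sqcup\cdots).$$
Restrict $\theta_j$ to $LG(W_{j+1})$. Take its free product over $LA$ with the identity on the letters of $Y_k$, $k\ge j+2$. This gives an embedding $\Theta_j:M_{j+1}\to M_j$ that fixes $A$. For $g\in G(W_i)$ and $j\ge i$,
$$\|\Theta_j(g_{j+1})-g_j\|_2\le\varepsilon_j|g_j|^{1/2}\le2^{-j}\big(|g|/L_i\big)^{1/2}. \tag{6.3}$$

These errors are summable. So for each $i\ge j_0$ and each $g\in\Gamma_c$, the limit
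$$\psi_i(g)=\lim_{j\to\infty}\Theta_i\Theta_{i+1}\cdots\Theta_{j-1}(g_j)$$
exists in the 2-norm. The map $\psi_i$ is a homomorphism into $\mathcal U(M_i)$, and $\tau(\psi_i(g))=0$ for $g\ne1$. It therefore extends to an embedding $L\Gamma_c\to M_i$. By Lemma 2.2,
$$L\Gamma_c\hookrightarrow M_i\hookrightarrow L\mathbb F_\infty\hookrightarrow L\mathbb F_2 .$$

### The lower bound

The embedding $\psi_i$ fixes $A$. By (6.3), $\|\psi_i(x)-x\|_2\le L_i^{-1/2}$ for every $x\in W_i$. By Proposition 5.3 and (6.1),
$$h(L\Gamma_c)\ge h\big(\psi_i(L\Gamma_c):M_i\big)\ge\eta_i\log\frac{\sqrt{L_i}}{1000}\longrightarrow c .$$
Thus $h(L\Gamma_c)=c$.

### Finite generation

The II$_1$ factor $P=L\Gamma_c$ is generated by $A$ and the sets $X_k\cup Y_k$, $k\ge j_0$. Choose increasing unital matrix subalgebras $Q_k\cong M_{4^k}(\mathbb C)$ of $P$, with increasing diagonals $D_k$. Let $\mathcal R$ be the hyperfinite factor they generate.

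The algebras $LA_k\cong\mathbb C^{4^k}$ also increase, and their minimal projections have equal traces. By comparison of projections, we can inductively choose unitaries $u_k\in P$ with
$$u_k(LA_k)u_k^*=D_k,\qquad u_{k+1}u_k^*\in D_k' .$$

For $k\ge j_0$, consider the unitaries $u_{k+1}u_k^*$ and $u_kxu_k^*$, for $x\in X_k\cup Y_k$. There are at most $2^k$ of them, and they commute with $D_k$. As matrices over $Q_k'\cap P$ they are diagonal, so together they have at most $8^k$ nonzero entries.

Place these entries in a single $3^k\times3^k$ block. This gives an element $y_k\in f_kPf_k$, where $f_k\in D_k$ is a projection of trace $(3/4)^k$. Since $\sum_{k\ge5}(3/4)^k<1$, the $f_k$ can be chosen mutually orthogonal.

Rescale so that $\|y_k\|\le2^{-k}$, and put $y=\sum_ky_k$. Then $LA$, $\mathcal R$, $u_{j_0}$ and $y$ generate $P$. Separable hyperfinite von Neumann algebras are finitely generated, so $P$ is too. This proves Theorem A. ∎

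## 7. Proof of Theorem C

Let $\mathbb X$ be an alphabet with infinitely many letters of every level. By Lemma 2.2, $M=LG(\mathbb X)$ is isomorphic to $L\mathbb F_\infty$. We extend injective group homomorphisms to group von Neumann algebras without changing notation.

**Lemma 7.1.** Let $W\subset\mathbb X$ and $F\subset LG(W)$ be finite, and let $\delta>0$. There exist:

- a finite nonempty $W^+\subset\mathbb X$ with $\eta(W^+)<\delta$;
- an injective homomorphism $\iota:G(W)\to G(W^+)$ fixing $A$;
- an automorphism $\theta$ of $M$ fixing $A$, with $\|\theta(\iota(y))-y\|_2<\delta$ for all $y\in F$.

*Proof.* Choose $k$ greater than every level in $W$, with $3\cdot4^{-k}<\delta$. Add to $W$ a set $U_0$ of $4^k+1$ letters of level $k$.

Apply Proposition 4.1 repeatedly, with $m=1$. First eliminate the original letters, using $U=U_0$, so that $\mu>1$. Then eliminate all but two letters of $U_0$, using those two as $U$, so that $\mu=2$. At each step take for $Y$ three unused letters of $\mathbb X$. Choose their levels so high that all these letters together have weight less than $4^{-k}$. The final alphabet $W^+$ has weight less than $3\cdot4^{-k}$.

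Extend each automorphism to $M$ by fixing the remaining letters. At each step, the error on the current image of $F$ tends to $0$ as $r\to\infty$. This holds for group elements by Proposition 4.1, and for all elements by approximation in the 2-norm. Choose the successive values of $r$ so that the errors sum to less than $\delta$, and compose the maps. ∎

Let $(z_i)$ be dense in $M$ for the 2-norm. We construct finite alphabets $W_n\subset\mathbb X$, injective homomorphisms $G(W_n)\to G(W_{n+1})$, automorphisms $\phi_n$ of $M$, and finite sets $F_n$. Start with a single letter as $W_1$, with $\phi_1=\mathrm{id}$ and $F_0=\emptyset$.

At step $n$, the algebras $LG(W)$ with $W\subset\mathbb X$ finite have dense union in $M$. So we can choose a finite $\widetilde W_n\supset W_n$ and elements $y_{n,1},\dots,y_{n,n}\in LG(\widetilde W_n)$ with
$$\|\phi_n(y_{n,i})-z_i\|_2<2^{-n}.$$
Let $F_n$ consist of these elements, the letters of $\widetilde W_n$, and the image of $F_{n-1}$. Apply Lemma 7.1 to $\widetilde W_n$ and $F_n$, with $\delta=2^{-n}$. Put $W_{n+1}=\widetilde W_n^+$ and $\phi_{n+1}=\phi_n\theta$, and use $\iota$ as the connecting map. Then
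$$\|\phi_{n+1}(\iota(y))-\phi_n(y)\|_2<2^{-n}\qquad(y\in F_n).$$

Let $\Gamma_\infty=\varinjlim G(W_n)$. The $\phi_n$ fix $A$ and converge on the image of every letter. Hence they converge on $\Gamma_\infty$ and define an embedding $\psi:L\Gamma_\infty\to M$. Summing the errors gives
$$\|\psi(y_{n,i})-z_i\|_2\le3\cdot2^{-n}\qquad(i\le n).$$
The range of $\psi$ is therefore a von Neumann subalgebra that is dense in the 2-norm, so it equals $M$.

Thus $L\Gamma_\infty\cong L\mathbb F_\infty$. Since $\eta(W_n)\to0$, Lemma 2.3 gives the remaining assertions of Theorem C. ∎

## 8. Two questions left open

Our groups are not finitely generated, since they map onto $A$. We do not know whether a finitely presented group can satisfy $0<h(L\Gamma)<\infty$.

The factors $L\Gamma_c$ sit inside $L\mathbb F_2$ much as Bernoulli shifts of finite entropy arise as factors of the Bernoulli shift of infinite entropy. We do not know whether the analogue of Ornstein's theorem holds, that is, whether $h$ classifies the II$_1$ subfactors of $L\mathbb F_2$ up to isomorphism.
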